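\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Kinf}{\mathbb{K}_{\infty}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\floor}[1]{\lfloor#1\rfloor}
\DeclareMathOperator{\res}{res}

\begin{document}
\title{The Rudnick--Sarnak conjecture in function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the fractional parts of $\alpha x^d$, with $x$ running over $\Fq[t]$, have Poissonian pair correlation, with a power-saving error term. We require that $d\geq2$, that the Laurent series $\alpha$ has Diophantine type less than $2+2/d$, and that the characteristic of the fixed field $\Fq$ is large in terms of $d$ and this type. In particular, the result covers every badly approximable $\alpha$. The number $2+2/d$ cannot be increased.
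\end{abstract}
\maketitle

\section{Introduction}
In \cite{RS}, Rudnick and Sarnak studied the spacings between the fractional parts of $\alpha n^d$, where $d\geq2$ is an integer and $\alpha$ is real. They proved that the pair correlation of this sequence is Poissonian for almost all $\alpha$, and they conjectured Poissonian spacings for every badly approximable $\alpha$. For $d=2$, Heath-Brown \cite[Conjecture 1]{HB} conjectured that the pair correlation is Poissonian for every Diophantine $\alpha$. In this paper we prove the pair correlation conjecture with $\Fq[t]$ in place of $\mathbb{Z}$. We do so in every degree and for every Diophantine $\alpha$, over each fixed finite field of sufficiently large characteristic.

Some notation is needed for the statements. Let $q$ be a power of a prime $p$, and put $\Kinf=\Fq((1/t))$. For $\beta\in\Kinf$, let $\deg\beta$ be the largest exponent of $t$ occurring in $\beta$, with $\deg0=-\infty$, and put $|\beta|=q^{\deg\beta}$. We write $\beta=\floor{\beta}+\{\beta\}$, where $\floor{\beta}$ is a polynomial and $\deg\{\beta\}<0$, and we put $\|\beta\|=|\{\beta\}|$. Haar measure on $\Kinf$ is normalised so that the set $|\beta|<1$ has volume $1$. We say that $\alpha\in\Kinf$ has \emph{type $\mu$} if there is a constant $c>0$ such that
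\[
\|n\alpha\|\geq c|n|^{1-\mu}\qquad\text{for all non-zero }n\in\Fq[t].
\]
The elements of type $2$ are the \emph{badly approximable} ones, and they include the quadratic irrationals. An element is \emph{Diophantine} if it has type $\mu$ for every $\mu>2$.

Let $\mc{S}_N$ be the set of $d$th powers of non-zero polynomials of degree less than $N$. The points $\{\alpha a\}$ with $a\in\mc{S}_N$ have mean spacing of order $q^{-N}$. For a ball $\mc{I}\subset\Kinf$, we therefore define their \emph{pair correlation} by
\[
\mc{R}_N(\mc{I})=\frac{q^N}{(\#\mc{S}_N)^2}\,\#\left\{(a,b)\in\mc{S}_N^2:\ a\neq b,\ t^N\{\alpha a-\alpha b\}\in\mc{I}\right\}.
\]
It is \emph{Poissonian} if $\mc{R}_N(\mc{I})$ tends to the volume of $\mc{I}$ for every $\mc{I}$.

\begin{thm}\label{thm:pair}
Let $d\geq2$ and $2\leq\mu<2+2/d$. There are positive numbers $p_0$ and $\eta$, depending only on $d$ and $\mu$, with the following property. If $p\geq p_0$ and $\alpha\in\Kinf$ has type $\mu$, then for every ball $\mc{I}$ we have
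\[
\mc{R}_N(\mc{I})=\mathrm{Vol}\,\mc{I}+O(q^{-\eta N})\qquad\text{as }N\rightarrow\infty.
\]
\end{thm}

For Diophantine $\alpha$ we may take $\mu=2+1/d$, so that $p_0$ depends on $d$ alone. Theorem \ref{thm:pair} comes from a more general asymptotic formula, which is uniform in the position of the ball and holds below the mean spacing. Let $\Phi\in\Fq[X,Y]$ be a form of degree $d$ without repeated factors. For $\gamma\in\Kinf$, write $\rho(N,R;\gamma)$ for the number of pairs $x,y\in\Fq[t]$ of degree less than $N$ such that
\[
\Phi(x,y)\neq0\qquad\text{and}\qquad\|\alpha\Phi(x,y)-\gamma\|<q^{-R}.
\]

\begin{thm}\label{thm:forms}
Under the hypotheses of Theorem \ref{thm:pair}, we have
\[
\rho(N,R;\gamma)=q^{2N-R}\left(1+O(q^{-\eta N})\right),
\]
uniformly for $\gamma\in\Kinf$ and integers $R$ with $0\leq R\leq(1+\eta)N$.
\end{thm}

This range passes the square-root barrier of the circle method. Indeed, orthogonality expresses the count in terms of $q^R$ exponential sums of length $q^{2N}$, and square-root cancellation in each of them would give an error of size $q^N$. That is as large as the main term when $R=N$. The Diophantine threshold in these theorems is sharp.

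\begin{thm}\label{thm:sharp}
Let $q$ be arbitrary, and let $d\geq2$ and $\mu>2+2/d$. Then there is an $\alpha\in\Kinf$ of type $\mu$ for which $\mc{R}_N(\mc{I})$ is unbounded when $\mc{I}$ is the ball $|\beta|<1$.
\end{thm}

The published results on the real problem are metric, or averaged, or concern specially constructed $\alpha$. For $d=2$, Heath-Brown \cite{HB} gave an algorithm producing admissible $\alpha$. For Diophantine $\alpha$, he also obtained the expected asymptotic when the window is long compared with the mean spacing, and he noted that the conjecture fails beyond type $3$. Marklof and Yesha \cite{MY} treated an averaged pair correlation for quadratic polynomials. For higher correlations, see \cite{RSZ} and \cite{LRT}. Over $\Fq[t]$, equidistribution of polynomial sequences goes back to Carlitz \cite{Car}, and is now understood in all characteristics \cite{CGLLW}. We know of no earlier proof of Poissonian pair correlation for any specific $\alpha$ in this setting. Our theorems say nothing about the real conjecture, about higher correlations, or about small characteristic.

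The proof regards the count as a point count on a variety of large dimension, governed by its singular locus as in the work of Hooley and Katz \cite{Hoo}. Sawin \cite{Saw1} combined such estimates with Katz's bounds for Betti numbers in order to work over a fixed large field. In \cite{Saw2}, following an idea of Pugin, he brought them into the circle method, and bounded the singular locus by logarithmic differentiation. We use that device in Lemma \ref{lem:log}; see also Hase-Liu \cite{HL} for general forms. Our Wronskian estimates are in the spirit of St\"ohr and Voloch \cite{SV} and of Bombieri and Pila \cite{BP}. The use of generic hyperplane sections goes back to Deligne and Skorobogatov \cite{Kat1,Sko}.

The paper is arranged as follows. In \S2 we turn the count into a system of equations and extract what we need from the Diophantine hypothesis. In \S3 we prove two Wronskian inequalities, and in \S4 we use them to bound the singular locus away from the \emph{diagonals}, where $\Phi(x,y)=0$. The diagonals are as large as the variety that we wish to count. Blowing them up can create components of excess dimension, but in \S5 we show that these lie over a small set. In \S6 we avoid that set by passing to a generic linear section. In \S7 we compute the top cohomology on this section and deduce the required point counts. The three theorems are proved in \S8. An appendix supplies the two Lefschetz theorems used in \S7.

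\section{The counting problem over function fields}
Until \S8 we fix $d,\mu,\Phi$ and $\alpha$ as in Theorem \ref{thm:forms}, and we assume that $p>8d^2$. Put $k=\overline{\mathbb{F}}_q$. We may make an invertible $\Fq$-linear change of variables in which the new variable $Y$ is any linear form over $\Fq$ not dividing $\Phi$. There are at least two non-proportional such forms. After absorbing a constant into $\alpha$, we then have
\begin{equation}\label{eq:Phi}
\Phi(X,Y)=\prod_{\zeta\in\Omega}(X-\zeta Y),
\end{equation}
where $\Omega\subset k$ has $d$ elements. Adding a polynomial to $\alpha$, we may also suppose that $\deg\alpha=0$. Put
\[
\delta=\frac12\min\left\{\frac{2(d+1)}{\mu d}-1,\ \frac{1}{4d^2}\right\},\qquad\eta=\frac{\delta}{8}.
\]
Let $N$ be large, and take $R=\floor{(1+\eta)N}$, so that $R\geq N$.

We use the symbols $\deg$, $\floor{\cdot}$ and $\{\cdot\}$ on $F((1/t))$ for every field $F$, and we write $\res\beta$ for the coefficient of $t^{-1}$ in $\beta$. Note that
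\begin{equation}\label{eq:dual}
\deg\{\beta\}<-M\iff\res(\beta z)=0\ \text{ for all }z\in F[t]\text{ with }\deg z<M.
\end{equation}
Let $\mc{P}$ be the $k$-space of polynomials of degree less than $N$. For $1\leq i\leq R$, put
\[
G_i(x,y)=\res\left(t^{i-1}\alpha\Phi(x,y)\right).
\]
These are forms of degree $d$ on $\mc{P}^2$, defined over $\Fq$. The inequality $\|\alpha\Phi(x,y)-\gamma\|<q^{-R}$ is equivalent to the system
\begin{equation}\label{eq:system}
G_i(x,y)=\res(t^{i-1}\gamma)\qquad(1\leq i\leq R).
\end{equation}
The linear combinations of the $G_i$ are the forms $\res(h\alpha\Phi(x,y))$ with $\deg h<R$.

The Diophantine hypothesis enters only through the next lemma.

\begin{lem}\label{lem:reduced}
There are a number $m=dN-(d+1)N/\mu+O(1)$ and polynomials $P_1,P_2,Q_1,Q_2\in\Fq[t]$, with $P_1Q_2-P_2Q_1=\pm1$, having the following property. Let $F\supseteq\Fq$ be a field, and let $n,w\in F[t]$ satisfy $\deg n\leq dN$ and $\deg(w-\alpha n)<-N$. Then
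\[
\deg(Q_iw-P_in)\leq m\qquad(i=1,2).
\]
\end{lem}
\begin{proof}
Let $P/Q$ be a convergent of $\alpha$, and let $Q^+$ be the next denominator. Then $\deg(Q\alpha-P)=-\deg Q^+$, so that $\deg Q^+\leq(\mu-1)\deg Q+O(1)$. Put $T=(d+1)N$. Let $P_2/Q_2$ be the first convergent with $\deg Q_2\geq T/\mu$, and let $P_1/Q_1$ be its predecessor. Then $\deg Q_2\leq T-T/\mu+O(1)$. The identity
\[
Q_iw-P_in=Q_i(w-\alpha n)+(Q_i\alpha-P_i)n
\]
bounds the degree in question by
\[
\max\{\deg Q_2-N,\ dN-\deg Q_2\}\leq dN-T/\mu+O(1).\qedhere
\]
\end{proof}

By the definition of $\delta$, we have
\begin{equation}\label{eq:m}
2m/d\leq(1-2\delta)N+O(1).
\end{equation}

We close this section with some conventions. Implied constants may depend on $d,\mu,q,\Phi$ and $\alpha$, except that those in $O_d(\cdot)$ depend only on $d$. The symbol $\mc{E}$ denotes a quantity of the shape $O_d(N/p)+O(1)$, not necessarily the same at each occurrence. The letter $\varpi$ denotes a monic irreducible polynomial over the field under discussion, and $v_\varpi$ is its valuation.

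\section{Wronskian inequalities}
We shall measure the dimension of a variety by the derivations of its function field. Let $F$ be a finitely generated field over $k$, and let $F_1$ be a field with $F^p\subseteq F_1\subseteq F$. Write $\mc{D}$ for the $F$-space of derivations of $F$ over $F_1$. When $F_1=F^p$, its dimension is the transcendence degree of $F$ over $k$.

These derivations act coefficientwise on $F((1/t))$. They preserve $F[t]$, never increase degrees, and annihilate $k((1/t))$. Put $K=F(t)$ and $K_1=F_1(t)$. The elements of $\mc{D}$ span the derivations of $K$ over $K_1$. We recall that any field between $K^p$ and $K$ is the common kernel of the derivations of $K$ which vanish on it.

\begin{lem}\label{lem:log}
\textup{(i)} Let $D\in\mc{D}$ and $f\in K^\times$. If $Df=0$ and $D\varpi\neq0$, then $p\mid v_\varpi(f)$.

\textup{(ii)} Let $y\in F[t]$ be non-zero, and let $\mc{D}'\subseteq\mc{D}$ be a subspace on which $D\mapsto Dy$ is injective. Then $\dim\mc{D}'\leq1+\sum\deg\varpi$, the sum being over the distinct factors $\varpi$ of $y$ not annihilated by $\mc{D}'$.
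\end{lem}
\begin{proof}
The function $Df/f-v_\varpi(f)D\varpi/\varpi$ is regular at $\varpi$. Since $\varpi$ is monic, we have $\deg D\varpi<\deg\varpi$, so $D\varpi$ is a unit at $\varpi$ if it is non-zero. This proves (i). For (ii), note that $Dy=0$ as soon as $D$ annihilates the leading coefficient of $y$ and the coefficients of the listed factors.
\end{proof}

Now fix $x,y\in F[t]$ of degree at most $N$, with $y\neq0$. Put
\[
\xi=x/y,\qquad s=\dim_F\{D\xi:D\in\mc{D}\},
\]
and suppose that $s\geq1$. Then $\xi\notin K_1$ and $\xi^p\in K_1$, so $\xi$ has degree $p$ over $K_1$. In particular, no non-zero form over $K_1$ of degree less than $p$ vanishes at $(x,y)$. For $g_1,\dots,g_n\in K$, write
\[
W_D(g_1,\dots,g_n)=\det(D^{i-1}g_j)_{1\leq i,j\leq n}.
\]

\begin{lem}\label{lem:wronskian}
Let $g_1,\dots,g_n\in F[t]$ be linearly independent over $K_1$, with all their ratios in $K_1(\xi)$. Then $W_D(g_1,\dots,g_n)\neq0$ whenever $D\xi\neq0$. Moreover, if $g_1',\dots,g_n'$ are obtained from the $g_j$ by a linear substitution over $k((1/t))$ of determinant $1$, then
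\[
\binom n2(s-1)\leq\sum_{j=1}^n\deg g_j'.
\]
\end{lem}
\begin{proof}
Let $\partial$ be the derivation of $K_1(\xi)$ over $K_1$ with $\partial\xi=1$. Its field of constants is $K_1$. Put $f_j=g_j/g_1$. By the Wronskian criterion for linear independence over the constants, the element $\Psi=g_1^nW_\partial(f_1,\dots,f_n)$ is non-zero.

On $K_1(\xi)$ we have $D=(D\xi)\partial$. Hence $D^i$ is $(D\xi)^i\partial^i$ plus a $K$-linear combination of lower powers of $\partial$. It follows that
\begin{equation}\label{eq:W}
W_D(g_1,\dots,g_n)=\Psi\cdot(D\xi)^{\binom n2}\qquad(D\in\mc{D}),
\end{equation}
which proves the first assertion.

The non-zero elements of an $s$-dimensional $F$-subspace of $K$ have $s$ distinct orders of vanishing at $t=0$. We can therefore choose $D$ and $D'$ such that $D\xi$ and $D'\xi$ are non-zero and $v_t(D\xi)\geq v_t(D'\xi)+s-1$. Since $W_{D'}(g_1,\dots,g_n)$ is a polynomial, \eqref{eq:W} shows that the non-zero polynomial $W_D(g_1,\dots,g_n)$ vanishes at $t=0$ to order at least $\binom n2(s-1)$. This polynomial equals $W_D(g_1',\dots,g_n')$, so its degree is at most $\sum\deg g_j'$.
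\end{proof}

The second inequality concerns a single function of $\xi$.

\begin{lem}\label{lem:degree}
Let $f$ be the value at $\xi$ of a rational function over $K_1$ of degree $e$, where $1\leq e\leq p/4$. Suppose that $f=cf_1/f_2$, with $c\in K_1^\times$ and $f_1,f_2\in F[t]$. Then
\[
e(s-1)\leq\deg f_1+\deg f_2+4e^2N/p.
\]
\end{lem}
\begin{proof}
We may take $c=1$. Put $L=\floor{p/e}-1$ and $n=(L+1)e$, so that $L\geq p/(2e)$ and $n\leq p$. Consider the $n$ polynomials
\[
f_1^if_2^{L-i}x^jy^{e-1-j}\qquad(0\leq i\leq L,\ 0\leq j<e).
\]
They are proportional to the elements $f^i\xi^j$ of $K_1(\xi)$. Write the rational function in lowest terms as $A(T)/B(T)$. The polynomials $A^iB^{L-i}T^j$ are linearly independent over $K_1$, since $1,T,\dots,T^{e-1}$ is a basis of $K_1(T)$ over $K_1(A/B)$. Their degrees are less than $p$, so their values at $\xi$ remain independent. Lemma \ref{lem:wronskian} now gives
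\[
\binom n2(s-1)\leq\frac{nL}{2}(\deg f_1+\deg f_2)+n(e-1)N.
\]
Dividing by $nL/2$ and using $n-1\geq Le$, we obtain the result.
\end{proof}

\section{The singular locus}
Let $\Sigma$ be the set of $(x,y)\in\mc{P}^2$ with $\Phi(x,y)\neq0$ at which $G_1,\dots,G_R$ all vanish and have linearly dependent differentials. This is a locally closed cone, and our aim is to show that its dimension is appreciably smaller than $N$.

Let $Z$ be an irreducible component of $\Sigma$, let $F=k(Z)$, and let $x,y\in F[t]$ be its generic point. By the freedom in the choice of variables in \eqref{eq:Phi}, we may suppose that $y\neq0$. We use the notation of \S3 with $F_1=F^p$, allowing for the moment that $s=0$. Thus $\dim\mc{D}=\dim Z$, and $D$ is determined by $(Dx,Dy)$. Put
\[
w=\floor{\alpha\Phi(x,y)},\qquad\lambda_i=Q_iw-P_i\Phi(x,y)\quad(i=1,2).
\]
Then $w\neq0$, since $\deg\alpha=0$, and $\deg(w-\alpha\Phi(x,y))<-R$. The $\lambda_i$ are not both zero, and they have degree at most $m$ by Lemma \ref{lem:reduced}.

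We first express the singularity of $(x,y)$ as a differential relation.

\begin{lem}\label{lem:relation}
There is an element $\theta\in K$ such that $D(w/y^d)=\theta D\xi$ for all $D\in\mc{D}$. In particular, we have $w/y^d\in K_1(\xi)$.
\end{lem}
\begin{proof}
By \eqref{eq:dual}, there is a non-zero $h\in F[t]$ with $\deg h<R$ such that $h\alpha\Phi_X(x,y)$ and $h\alpha\Phi_Y(x,y)$ have fractional parts of degree less than $-N$. Call their polynomial parts $A_1$ and $A_2$. Both $h(w-\alpha\Phi(x,y))$ and $hD(w-\alpha\Phi(x,y))$ have negative degree. Taking polynomial parts, and using Euler's identity, we obtain
\[
d\cdot hw=A_1x+A_2y,\qquad hDw=A_1Dx+A_2Dy.
\]
Hence $h(yDw-d\cdot wDy)=A_1(yDx-xDy)$, and we may take $\theta=A_1/(hy^{d-1})$. Every derivation of $K$ over $K_1(\xi)$ therefore annihilates $w/y^d$, which gives the last assertion.
\end{proof}

The derivations which annihilate $\xi$ are accounted for by a common factor.

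\begin{lem}\label{lem:factor}
There is a non-zero $g\in F[t]$ with $g\mid x$, $g\mid y$ and $g^d\mid w$, such that
\[
\dim Z\leq s+\deg g+\mc{E}.
\]
\end{lem}
\begin{proof}
Let $\mc{D}'$ be the space of $D\in\mc{D}$ with $D\xi=0$. It has dimension $\dim Z-s$, and $D\mapsto Dy$ is injective on it. Consider the factors $\varpi$ of $y$ not annihilated by $\mc{D}'$. Those with $v_\varpi(y)\geq p/d$ have total degree at most $dN/p$.

For each of the others, both $\xi$ and $w/y^d$ have valuation greater than $-p$. These functions are annihilated by $\mc{D}'$, so their valuations are non-negative by Lemma \ref{lem:log}(i). Thus $\varpi\mid x$ and $\varpi^d\mid w$. Take $g$ to be the product of these $\varpi$, and apply Lemma \ref{lem:log}(ii).
\end{proof}

We now replace $x,y,w,\lambda_i$ by $x/g,y/g,w/g^d,\lambda_i/g^d$. This changes neither $\xi$ nor $w/y^d$. With $N'=N-\deg g$ and $m'=m-d\deg g$, we have
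\begin{equation}\label{eq:sizes}
\deg x,\deg y\leq N',\qquad\deg(w-\alpha\Phi(x,y))\leq-N',\qquad\deg\lambda_i\leq m'.
\end{equation}
In particular $m'\geq0$, so \eqref{eq:m} gives $N'\geq N/2-O(1)$.

It remains to bound $s$, and for this we may suppose that $s\geq1$. Put $b=d^2$ and $a=b+d$, and consider the $a+b$ polynomials
\begin{equation}\label{eq:family}
x^iy^{a-1-i}\quad(0\leq i<a),\qquad x^iy^{b-1-i}w\quad(0\leq i<b).
\end{equation}
By Lemma \ref{lem:relation}, they all lie in $y^{a-1}K_1(\xi)$. There are two cases.

\begin{lem}\label{lem:independent}
If the polynomials \eqref{eq:family} are linearly independent over $K_1$, then $s\leq1+(1-1/(2d^2))N'$.
\end{lem}
\begin{proof}
Replacing $w$ by $w-\alpha\Phi(x,y)$ in \eqref{eq:family} is a substitution of the kind allowed in Lemma \ref{lem:wronskian}. By \eqref{eq:sizes}, we obtain
\[
\binom{a+b}{2}(s-1)\leq\big(a(a-1)+b(b-2)\big)N'.
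\]
Now
\[
\binom{a+b}{2}-a(a-1)-b(b-2)=\frac{3d^2+d}{2}\geq\frac{(2d^2+d)^2}{4d^2}\geq\frac{1}{2d^2}\binom{a+b}{2},
\]
and the lemma follows.
\end{proof}

In the other case, $w$ is a rational function of $x$ and $y$ of bounded degree. Here we use the small polynomials $\lambda_i$.

\begin{lem}\label{lem:dependent}
If the polynomials \eqref{eq:family} are linearly dependent over $K_1$, then $s\leq2m'/d+\mc{E}$.
\end{lem}
\begin{proof}
We begin by bounding the height of a relation. Take a minimal dependent subfamily $g_1,\dots,g_n$, and a relation $\sum c_jg_j=0$ with coprime coefficients $c_j\in F^p[t]$. Choose $D$ with $D\xi\neq0$. The vector $(c_j)$ lies in the kernel of the $(n-1)\times n$ matrix $(D^{i-1}g_j)$, which has rank $n-1$ by Lemma \ref{lem:wronskian}. It is therefore proportional to the vector of signed maximal minors, and so $\deg c_j=O_d(N)$.

After removing a common factor in $F^p[t][X,Y]$, the relation takes the form
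\begin{equation}\label{eq:rational}
H_2(x,y)w=H_1(x,y).
\end{equation}
Here $H_2$ and $H_1$ are coprime non-zero forms, of degrees $r<d^2$ and $r+d$ respectively. Their coefficients lie in $F^p[t]$ and have degree $O_d(N)$. Put
\[
J=\{\zeta\in\Omega:H_1(\zeta,1)=0\},\qquad j=\#J,\qquad\Theta=\prod_{\zeta\in J}H_2(\zeta,1).
\]
Then $\Theta$ is a non-zero element of $F^p[t]$ of degree $O_d(N)$.

We next enlarge the field of constants. By Lemma \ref{lem:log}(i), the irreducible factors of $\Theta$ in $F[t]$ which do not lie in $F^p[t]$ have multiplicity at least $p$. Their total degree is therefore $O_d(N/p)$. From now on, let $F_1$ be the field generated over $F^p$ by their coefficients, and redefine $\mc{D}$, $K_1$ and $s$ accordingly. This lowers $s$ by $O_d(N/p)$ at most, so it suffices to bound the new $s$. We may again suppose that $s\geq1$.

Say that $\varpi\in F[t]$ is \emph{moving} if it does not lie in $F_1[t]$. The \emph{moving part} of a non-zero polynomial is the product of its moving factors, taken with multiplicity. A polynomial and its moving part differ by a factor in $F^\times K_1^\times$. By construction, $\Theta$ has no moving factor.

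Write $x=g_0x'$ and $y=g_0y'$, with $x'$ and $y'$ coprime. For $\zeta\in\Omega$, let $u_\zeta$ be the moving part of $x'-\zeta y'$, and put $n_\zeta=\deg u_\zeta$. The $u_\zeta$ are pairwise coprime. Applying Lemma \ref{lem:degree} to $(\xi-\zeta)/(\xi-\zeta')$, we find that
\begin{equation}\label{eq:two}
s\leq n_\zeta+n_{\zeta'}+\mc{E}\qquad(\zeta\neq\zeta').
\end{equation}

Suppose that $\zeta\in J$ and $\varpi\mid u_\zeta$. Then
\[
H_2(x',y')\equiv H_2(\zeta,1)(y')^r\not\equiv0\pmod\varpi,
\]
while $x'-\zeta y'$ divides $H_1(x',y')$. Since $w=g_0^dH_1(x',y')/H_2(x',y')$, it follows that $u_\zeta\mid w$. Also $u_\zeta\mid\Phi(x,y)$. Hence $\prod_{\zeta\in J}u_\zeta$ divides both $\lambda_1$ and $\lambda_2$.

By \eqref{eq:rational}, the quotient $w/\Phi(x,y)$ is a rational function of $\xi$ of degree exactly $r+d-j$. If this degree is positive, then it is also the degree of $\lambda_1/\lambda_2$, which is a M\"obius transform of $w/\Phi(x,y)$ over $K_1$. We cancel the common factor just found and apply Lemma \ref{lem:degree}, obtaining
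\begin{equation}\label{eq:main}
(r+d-j)s+2\sum_{\zeta\in J}n_\zeta\leq2m'+\mc{E}.
\end{equation}
If $r+d-j=0$, then \eqref{eq:main} still holds, because some $\lambda_i$ is non-zero.

When $j=0$, or when $j=1$ and $r\geq1$, the lemma follows at once from \eqref{eq:main}. When $j\geq2$, averaging \eqref{eq:two} over pairs in $J$ gives $js\leq2\sum_{\zeta\in J}n_\zeta+\mc{E}$, and the lemma follows again.

There remains the case $J=\{\zeta\}$ and $r=0$, in which $H_2=\Theta$. The two forms $Q_iH_1-P_i\Theta\Phi$ are divisible by $X-\zeta Y$. They are not both divisible by its square, since $\Theta\Phi$ is a linear combination of them. Thus, for some $i$, we have
\[
\Theta\lambda_i=g_0^d\,(x'-\zeta y')H(x',y'),
\]
where $H$ is a form of degree $d-1$ over $F^p[t]$ with $H(\zeta,1)\neq0$. The moving part of $H(x',y')$ therefore has degree at most $m'-n_\zeta$. Apply Lemma \ref{lem:degree} to $H(x',y')/(x'-\zeta y')^{d-1}$, which has degree $d-1$ as a function of $\xi$. This gives
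\[
(d-1)s\leq m'+(d-2)n_\zeta+\mc{E}.
\]
Meanwhile, \eqref{eq:main} reads
\[
(d-1)s\leq2m'-2n_\zeta+\mc{E}.
\]
Twice the first inequality, added to $d-2$ times the second, yields $d(d-1)s\leq2(d-1)m'+\mc{E}$. This completes the proof.
\end{proof}

\begin{cor}\label{cor:Sigma}
We have $\dim\Sigma\leq(1-2\delta)N+\mc{E}$.
\end{cor}
\begin{proof}
We combine Lemma \ref{lem:factor} with the last two lemmata. In the case of Lemma \ref{lem:independent}, we obtain
\[
\dim Z\leq N-\frac{N'}{2d^2}+\mc{E}\leq N-\frac{N}{4d^2}+\mc{E}.
\]
In the case of Lemma \ref{lem:dependent}, and also when $s=0$, we obtain
\[
\dim Z\leq\deg g+2m'/d+\mc{E}\leq2m/d+\mc{E}.
\]
The corollary now follows from \eqref{eq:m} and the definition of $\delta$.
\end{proof}

\section{The diagonals}
Near a diagonal $x=\zeta y$, the first-order part of $\Phi(x,y)$ is a non-zero constant times $y^{d-1}z$, where $z=x-\zeta y$. This leads to the equations $\deg\{\alpha y^{d-1}z\}<-R$. We do not bound their singular locus, but only its projection to the variable $y$.

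For non-zero $y\in\mc{P}$, define the vector spaces
\begin{align*}
\mc{Z}_y&=\{z\in k[t]:\ \deg z<N,\ \deg\{\alpha y^{d-1}z\}<-R\},\\
\mc{H}_y&=\{h\in k[t]:\ \deg h<R,\ \deg\{\alpha y^{d-1}h\}<-N\}.
\end{align*}
Let $\mc{U}_y$ be the span of the products $hz$ with $h\in\mc{H}_y$ and $z\in\mc{Z}_y$. Let $\mc{B}$ be the set of non-zero $y$ for which some non-zero $u\in\mc{U}_y$ satisfies
\begin{equation}\label{eq:bad}
\deg\{\alpha y^{d-2}u\}<-N.
\end{equation}
Membership of $\mc{B}$ is decided by the ranks of certain matrices. Thus $\mc{B}$ is a constructible cone, and its definition is compatible with extension of the ground field.

\begin{lem}\label{lem:B}
We have $\dim\mc{B}\leq(1-2\delta)N+\mc{E}$.
\end{lem}
\begin{proof}
Let $Z\subseteq\mc{B}$ be an irreducible variety, with function field $F$ and generic point $y\in F[t]$. Use the notation of \S3 with $F_1=F^p$, and form the above spaces over $F$. There is a non-zero $u\in\mc{U}_y$ satisfying \eqref{eq:bad}. In particular, $\mc{Z}_y$ and $\mc{H}_y$ are non-zero.

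Put $\beta=\alpha y^{d-1}$. For $z\in\mc{Z}_y$ and $h\in\mc{H}_y$, the polynomial
\[
h\floor{\beta z}-z\floor{\beta h}=z\{\beta h\}-h\{\beta z\}
\]
has negative degree, and so vanishes. Hence there is a single $\theta\in K$ with $\floor{\beta z}=\theta z$ and $\floor{\beta h}=\theta h$ for all such $z$ and $h$.

Let $D\in\mc{D}$. Then $hz\theta$ and $hzD\theta=hD(\theta z)-\theta hDz$ are polynomials. On the other hand, both
\[
hz(\beta-\theta)=h\{\beta z\}\qquad\text{and}\qquad hzD(\beta-\theta)=hD\{\beta z\}-\{\beta h\}Dz
\]
have negative degree. By linearity, it follows that $u\theta=\floor{u\beta}$ and $uD\theta=\floor{uD\beta}$. With $A=\floor{\alpha y^{d-2}u}$, the condition \eqref{eq:bad} turns these identities into
\[
u\theta=Ay,\qquad uD\theta=(d-1)ADy.
\]
Therefore $D(\theta/y^{d-1})=0$.

Fix a non-zero $z\in\mc{Z}_y$, and put $n=y^{d-1}z$ and $w=\floor{\alpha n}=\theta z$. Then $w\neq0$, and $w/n$ is annihilated by $\mc{D}$. Consider the factors $\varpi$ of $y$ not annihilated by $\mc{D}$. Those with $v_\varpi(n)\geq p$ have total degree at most $dN/p$. By Lemma \ref{lem:log}(i), the others satisfy $v_\varpi(w)\geq v_\varpi(n)\geq d-1$.

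Let $g$ be the product of the latter factors. Then $g^{d-1}$ divides both polynomials $Q_iw-P_in$, which are not both zero. Lemma \ref{lem:reduced} gives $\deg g\leq m/(d-1)\leq2m/d$. The result follows from Lemma \ref{lem:log}(ii) and \eqref{eq:m}.
\end{proof}

We now choose $p_0>8d^2$, depending only on $d$ and $\mu$, so large that the terms $O_d(N/p)$ in Corollary \ref{cor:Sigma} and Lemma \ref{lem:B} are at most $\delta N/2$ for $p\geq p_0$. We also require that $p_0^{\eta}\geq(d+2)^5$. Henceforth $p\geq p_0$. For large $N$, we then have
\begin{equation}\label{eq:dimensions}
\dim\Sigma\leq(1-\delta)N\qquad\text{and}\qquad\dim\mc{B}\leq(1-\delta)N.
\end{equation}

\section{Linear sections}
Write $\PP=\PP(\mc{P}^2)$. Let $\Delta_\zeta\subset\mc{P}^2$ be the subspace $x=\zeta y$, and let $U\subset\PP$ be the complement of the $d$ disjoint linear spaces $\PP(\Delta_\zeta)$. Put
\[
l=\floor{(1+\delta)N},\qquad\nu=2N-1-R,\qquad\nu'=l-1-R,
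\]
so that $\nu'\geq\delta N/2-2$.

Let $\Lambda\subset\mc{P}^2$ be a subspace of dimension $l$ over $k$, with $\Lambda+\Delta_\zeta=\mc{P}^2$ for every $\zeta$. Put $L_\zeta=\Lambda\cap\Delta_\zeta$. We regard $L_\zeta$ as a subspace of $\mc{P}$ of dimension $l-N$, by means of the coordinate $y$. Let $\mc{X}$ be the blow-up of $\PP(\Lambda)$ along the spaces $\PP(L_\zeta)$. It is smooth, and its exceptional divisor $E$ is the disjoint union of the varieties
\[
E_\zeta=\PP(L_\zeta)\times\PP(\mc{P}).
\]
Moreover, $\mc{X}\setminus E=\PP(\Lambda)\cap U$.

The projections $(x,y)\mapsto x-\zeta y$, followed by the Segre embedding, give a morphism $\pi$ from $\mc{X}$ to a projective space. Its fibres have dimension at most $1$, because prescribing two of the projections up to scalars confines $(x,y)$ to a plane. By \eqref{eq:Phi}, each $G_i$ is a multilinear function of the $d$ projections. It thus defines a section $\widetilde G_i$ of $\pi^*\mc{O}(1)$ which is the pull-back of a linear form. Locally we have $G_i=\epsilon\widetilde G_i$, where $\epsilon$ is an equation for $E$. On $E_\zeta$, with coordinates $(y,z)$, the section $\widetilde G_i$ is a non-zero constant times $\res(t^{i-1}\alpha y^{d-1}z)$.

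\begin{lem}\label{lem:transversal}
For all $\Lambda$ in a dense open subset of the Grassmannian, the sections $\widetilde G_1,\dots,\widetilde G_R$ have linearly independent differentials at each of their common zeros on $\mc{X}$. The same holds for their restrictions to $E$.
\end{lem}
\begin{proof}
By \eqref{eq:dimensions}, a generic $\Lambda$ does not meet $\Sigma$. The assertion on $\mc{X}\setminus E$ then follows from Bertini's theorem for smooth locally closed subvarieties of $\PP$. It remains to prove the assertion for the restrictions to $E_\zeta$, since this implies the assertion for $\mc{X}$ at points of $E_\zeta$.

Partition $\mc{P}\setminus\{0\}$ into finitely many smooth locally closed cones $\mc{Y}$, on each of which $\dim\mc{Z}_y$ is constant. For generic $\Lambda$, the subspace $L_\zeta$ is generic of dimension at most $\delta N$. So it does not meet $\mc{B}$, by \eqref{eq:dimensions}, and it is transversal to each $\mc{Y}$, by Bertini's theorem.

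Suppose that the differentials on $E_\zeta$ are dependent at a common zero $(y,z)$, with $y\in\mc{Y}$. Then $z\in\mc{Z}_y$. By \eqref{eq:dual}, there is a non-zero $h\in\mc{H}_y$ such that the functional
\[
\phi(\dot y)=\res(\alpha y^{d-2}hz\dot y)
\]
vanishes on $L_\zeta$.

We claim that $\phi$ also vanishes on the tangent space $T_y\mc{Y}$. The spaces $\mc{Z}_y$ form a vector bundle over $\mc{Y}$, so $z$ extends to a local section of it. Differentiating along $\dot y\in T_y\mc{Y}$, we find a polynomial $\dot z\in\mc{P}$ with
\[
\deg\{(d-1)\alpha y^{d-2}z\dot y+\alpha y^{d-1}\dot z\}<-R.
\]
Multiplying by $h$ and taking residues gives $(d-1)\phi(\dot y)=0$, as claimed.

Since $L_\zeta+T_y\mc{Y}=\mc{P}$, we conclude that $\phi=0$. Thus $u=hz$ satisfies \eqref{eq:bad}, and so $y\in\mc{B}$. This is a contradiction.
\end{proof}

Lemma \ref{lem:transversal} is unaffected by an invertible linear substitution among the $G_i$. If the right hand sides in \eqref{eq:system} are not all zero, we make such a substitution over $\Fq$, so that the system becomes
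\begin{equation}\label{eq:inhom}
G_1=\dots=G_{R-1}=0,\qquad G_R=1.
\end{equation}
For $r\in\{R-1,R\}$, let $V_r\subset U$ be the zero locus of $G_1,\dots,G_r$.

\begin{cor}\label{cor:fewer}
For $\Lambda$ as in Lemma \ref{lem:transversal}, the common zeros of $\widetilde G_1,\dots,\widetilde G_{R-1}$ on $\mc{X}$ at which their differentials are dependent form a closed set of dimension at most $1$. The same holds on $E$. In particular, their zero locus on $\mc{X}$ has dimension at most $\nu'+1$, and $\dim V_{R-1}\leq\nu+1$.
\end{cor}
\begin{proof}
By Lemma \ref{lem:transversal}, the section $\widetilde G_R$ has no zero on either of the two closed sets. Their images under $\pi$ are therefore both complete and affine, and hence finite. This proves the first two assertions, and the bound $\nu'+1$ follows. The last bound holds because a generic linear section of codimension $\nu-\nu'$ lowers dimensions by exactly that amount.
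\end{proof}

\section{Cohomological estimates}
We work with geometric $\ell$-adic cohomology, where $\ell\neq p$. For $r\in\{R-1,R\}$, let $\mc{K}_r$ be the cone of the Gysin morphism
\[
\overline{\mathbb{Q}}_{\ell,V_r}\longrightarrow\overline{\mathbb{Q}}_{\ell,U}(r)[2r]
\]
described in Appendix A, extended by zero to $\PP$. It is defined over $\Fq$. By the trace formula, the alternating trace of Frobenius on its cohomology is
\begin{equation}\label{eq:trace}
q^{-r}\#U(\Fq)-\#V_r(\Fq).
\end{equation}

Let $T\subset\mc{P}^2$ be the variety \eqref{eq:inhom}, and put $T^\circ=V_{R-1}\setminus V_R$. Since $G_R$ vanishes on the diagonals, $T^\circ$ is closed in the complement of the hypersurface $G_R=0$, and so is affine. The map $T\rightarrow T^\circ$ is an \'etale torsor under the $d$th roots of unity. The direct image of $\Ql$ is thus $\Ql\oplus\mc{F}$, where $\mc{F}$ is geometrically the sum of the $d-1$ Kummer sheaves attached to the non-trivial characters. We extend $\mc{F}$ by zero to $\PP$. The alternating trace of Frobenius on its cohomology is
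\begin{equation}\label{eq:trace2}
\#T(\Fq)-\#T^\circ(\Fq).
\end{equation}

\begin{lem}\label{lem:vanishing}
Let $\mc{K}$ be one of $\mc{K}_R$, $\mc{K}_{R-1}$ and $\mc{F}$. Then
\[
H^j(\PP,\mc{K})=0\qquad\text{for }j>2\nu-\nu'+4.
\]
\end{lem}
\begin{proof}
By Corollary \ref{cor:fewer}, the support of $\mc{H}^i(\mc{K})$ has dimension at most $\nu+1-i$ for every $i$. We apply Lemma \ref{lem:generic} with $a=\nu+1$ and $c=\nu-\nu'$. It then suffices to prove, for $\Lambda$ as in Lemma \ref{lem:transversal}, that
\begin{equation}\label{eq:slice}
H^j(\PP(\Lambda),\mc{K})=0\qquad\text{for }j>\nu'+4.
\end{equation}

Suppose first that $\mc{K}=\mc{K}_r$. Let $\mc{K}(\mc{X})$ and $\mc{K}(E)$ be the Gysin cones of $\widetilde G_1,\dots,\widetilde G_r$ on $\mc{X}$ and $E$. Since these cones are compatible with restriction, there is an exact sequence
\[
H^{j-1}(E,\mc{K}(E))\longrightarrow H^j(\PP(\Lambda),\mc{K}_r)\longrightarrow H^j(\mc{X},\mc{K}(\mc{X})).
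\]
Lemma \ref{lem:transversal} and Corollary \ref{cor:fewer} allow us to apply Lemma \ref{lem:lefschetz} to both $\mc{X}$ and $E$. The outer groups therefore vanish for $j>\nu'+3$, and \eqref{eq:slice} follows.

Now suppose that $\mc{K}=\mc{F}$. Let $W\subset\mc{X}$ be the zero locus of $\widetilde G_1,\dots,\widetilde G_{R-1}$, so that $\dim W\leq\nu'+1$. The affine variety $W^\circ=T^\circ\cap\PP(\Lambda)$ is the complement in $W$ of the locus $\epsilon\widetilde G_R=0$. Let $\iota:W^\circ\rightarrow W$ be the inclusion, and let $\mc{C}$ be the cone of $\iota_!\mc{F}\rightarrow R\iota_*\mc{F}$.

By Lemma \ref{lem:transversal} and Corollary \ref{cor:fewer}, at all points of $W\setminus W^\circ$ outside a closed set of dimension at most $1$, the variety $W$ is smooth and $\epsilon\widetilde G_R$ defines a reduced normal crossings divisor. Near such a point, our torsor is obtained by extracting a $d$th root of a unit times $(\epsilon\widetilde G_R)^{-1}$. Each summand of $\mc{F}$ thus has non-trivial tame monodromy around every branch, and so the stalk of $\mc{C}$ vanishes there. Hence $\mc{C}$ is supported in dimension at most $1$.

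By Artin's vanishing theorem, the stalks of $\mc{C}$ vanish in degrees above $\nu'+1$, and so do the groups $H^j(W^\circ,\mc{F})$. In particular, $H^j(W,\mc{C})=0$ for $j>\nu'+3$. The exact sequence
\[
H^{j-1}(W,\mc{C})\longrightarrow H^j_c(W^\circ,\mc{F})\longrightarrow H^j(W^\circ,\mc{F})
\]
now gives \eqref{eq:slice}.
\end{proof}

To pass to point counts, we use two theorems. By Deligne \cite[Th\'eor\`eme 3.3.1]{Del2}, the eigenvalues of Frobenius on $H^j_c$ of a variety over $\Fq$ have absolute value at most $q^{j/2}$. By Katz \cite[Theorem 12]{Kat2}, a closed subset of affine $n$-space defined by $r$ equations of degree at most $d$ has compactly supported Betti numbers with sum at most $3(d+2)^{n+r}$.

\begin{lem}\label{lem:counts}
The quantities \eqref{eq:trace} and \eqref{eq:trace2} are $O(q^{\nu-\eta N})$.
\end{lem}
\begin{proof}
The zero locus of $G_1,\dots,G_r$ in $\PP$ is the disjoint union of $V_r$ and $d$ projective spaces. Decompose $\PP$ into $2N$ affine spaces, and apply Katz's bound on each. The long exact sequences of compactly supported cohomology show that the Betti numbers of $V_r$ have sum $O((d+2)^{5N})$. The same is true of $U$ and of $T$.

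The group $H^j(\PP,\mc{F})$ is a direct summand of $H^j_c(T)$, and there are exact sequences
\[
H_c^{j+2r}(U)(r)\longrightarrow H^j(\PP,\mc{K}_r)\longrightarrow H_c^{j+1}(V_r).
\]
So in each case the total dimension is $O((d+2)^{5N})$, and the eigenvalues in degree $j$ have absolute value at most $q^{(j+1)/2}$. By Lemma \ref{lem:vanishing}, the traces are
\[
\ll(d+2)^{5N}q^{\nu-\nu'/2}\ll(d+2)^{5N}q^{\nu-2\eta N}.
\]
Since $q^\eta\geq(d+2)^5$, the lemma follows.
\end{proof}

\section{Conclusion}
We first prove Theorem \ref{thm:forms}. A ball of radius $q^{-R}$ is a disjoint union of balls of any given smaller radius, so it suffices to treat $R=\floor{(1+\eta)N}$. We may also suppose that $N$ is large. Note that
\[
(q-1)\#U(\Fq)=q^{2N}+O(q^N).
\]
If the right hand sides in \eqref{eq:system} all vanish, then Lemma \ref{lem:counts} gives
\[
\rho(N,R;\gamma)=(q-1)\#V_R(\Fq)=q^{2N-R}+O(q^{2N-R-\eta N}).
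\]
Otherwise $\rho(N,R;\gamma)=\#T(\Fq)$, and the same lemma gives
\begin{align*}
\rho(N,R;\gamma)&=\#V_{R-1}(\Fq)-\#V_R(\Fq)+O(q^{\nu-\eta N})\\
&=(q^{1-R}-q^{-R})\#U(\Fq)+O(q^{\nu-\eta N})\\
&=q^{2N-R}+O(q^{2N-R-\eta N}).
\end{align*}
None of the implied constants depends on $\gamma$. This proves Theorem \ref{thm:forms}.

For Theorem \ref{thm:pair}, take $\Phi=X^d-Y^d$, and let $\mc{I}$ be the ball $|\beta-\beta_0|<q^{-\sigma}$, where $\sigma\in\mathbb{Z}$. Put $R=N+\sigma$ and $\gamma=t^{-N}\beta_0$. For large $N$, the condition $t^N\{\beta\}\in\mc{I}$ is equivalent to $\|\beta-\gamma\|<q^{-R}$.

The pairs with $xy=0$ make a negligible contribution to $\rho(N,R;\gamma)$. Indeed, if $M$ polynomials $x$ of degree less than $N$ have $\{\alpha x^d\}$ in a single ball of radius $q^{-R}$, then
\[
M^2\leq\rho(N,R;0)+dq^N\ll q^N.
\]
With $\kappa=\gcd(d,q-1)$, each element of $\mc{S}_N$ has exactly $\kappa$ roots of order $d$ in $\Fq[t]$, and $\#\mc{S}_N=(q^N-1)/\kappa$. Hence
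\[
\mc{R}_N(\mc{I})=\frac{q^N}{(q^N-1)^2}\left(\rho(N,R;\gamma)+O(q^{N/2})\right)=q^{-\sigma}+O(q^{-\eta N}),
\]
where the implied constants may now depend on $\mc{I}$. This proves Theorem \ref{thm:pair}.

Finally we prove Theorem \ref{thm:sharp}. Let $a_1$ be a large multiple of $d$, and put $a_{j+1}=d\floor{\mu a_j/d}$, so that $a_{j+1}>2a_j$. Define
\[
\alpha=\sum_{j\geq1}t^{-a_j}.
\]
The folding lemma \cite{PS} states that if $P/Q=[0;c_1,\dots,c_n]$, with $Q$ the usual convergent denominator, then
\[
\frac PQ+\frac{(-1)^n}{cQ^2}=[0;c_1,\dots,c_n,c,-c_n,\dots,-c_1].
\]
Passing from the $j$th partial sum of $\alpha$ to the next therefore appends a partial quotient of degree $a_{j+1}-2a_j$, followed by the earlier ones up to sign and order. It follows that the partial quotient after a convergent with denominator $Q$ has degree at most $(\mu-2)\deg Q+a_1$. Thus $\alpha$ has type $\mu$.

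Now take $N=\floor{a_{j+1}/(d+1)}$. If $x$ and $y$ have degree less than $N$ and are divisible by $t^{a_j/d}$, then
\[
\|\alpha(x^d-y^d)\|<q^{dN-a_{j+1}}\leq q^{-N}.
\]
Since $a_j/d=(d+1)N/(\mu d)+O(1)$, these pairs alone give
\[
\mc{R}_N(\mc{I})\gg q^{N-2a_j/d}\gg q^{(1-2(d+1)/(\mu d))N}.
\]
The exponent is positive because $\mu>2+2/d$. Letting $j\rightarrow\infty$, we obtain Theorem \ref{thm:sharp}.

\appendix
\section{Lefschetz theorems}
We record here two variants of the weak Lefschetz theorem, in the forms used in \S7. Both rest on Artin's vanishing theorem \cite[Expos\'e XIV]{SGA4}: a constructible sheaf on an affine variety over $k$ has no cohomology in degrees exceeding the dimension of its support. The first is a form of Deligne's theorem on generic hyperplane sections (see \cite{Kat1} and \cite{Sko}).

\begin{lem}\label{lem:generic}
Let $\mc{K}$ be a bounded constructible complex on $\PP^M$ over $k$, such that the support of $\mc{H}^i(\mc{K})$ has dimension at most $a-i$ for every $i$. Then every dense open set of linear subspaces of codimension $c$ contains a subspace $\Pi$ for which there are surjections
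\[
H^{j-2c}(\Pi,\mc{K})(-c)\longrightarrow H^j(\PP^M,\mc{K})\qquad(j\geq a+c).
\]
\end{lem}
\begin{proof}
Let $I$ be the inclusion of the universal hyperplane in $\PP^M\times\check\PP^M$. Both varieties are smooth over $\PP^M$, so $I^!$ and $I^*(-1)[-2]$ agree on the pull-back of $\mc{K}$. By Deligne's generic base change theorem \cite[Th.\ finitude, 1.9]{Del1}, it follows that $i^!\mc{K}\cong i^*\mc{K}(-1)[-2]$ for a generic hyperplane $i:H\rightarrow\PP^M$.

Artin's theorem gives $H^j(\PP^M\setminus H,\mc{K})=0$ for $j>a$. Hence
\[
H^{j-2}(H,\mc{K})(-1)\longrightarrow H^j(\PP^M,\mc{K})
\]
is surjective for $j>a$. For generic $H$, the restriction of $\mc{K}$ satisfies the support condition with $a-1$ in place of $a$. We repeat this step $c$ times. At each stage we choose the hyperplane generically, so that it still contains a member of the given open set.
\end{proof}

Let $\sigma_1,\dots,\sigma_r$ be sections of a line bundle on a variety $\mc{Y}$, and let $i:W\rightarrow\mc{Y}$ be their common zero locus. The product of their localised first Chern classes lies in $H^{2r}_W(\mc{Y},\Ql(r))$; see \cite[Cycle, \S2]{Del1}. It defines morphisms
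\begin{equation}\label{eq:gysin}
i_*\Ql\longrightarrow i_*i^!\Ql(r)[2r]\longrightarrow\Ql(r)[2r].
\end{equation}
We call the composite the \emph{Gysin morphism}, and write $\mc{K}(\mc{Y})$ for its cone. The Gysin morphism is compatible with restriction to subvarieties. By purity, the first arrow in \eqref{eq:gysin} is an isomorphism at every point of $W$ where $\mc{Y}$ is smooth and the $\sigma_j$ have independent differentials.

\begin{lem}\label{lem:lefschetz}
Let $\mc{Y}$ be a smooth projective variety over $k$ of pure dimension $a\geq r$, and let $\pi:\mc{Y}\rightarrow\PP^M$ have fibres of dimension at most $1$. Suppose that $\sigma_1,\dots,\sigma_r$ are pull-backs of linear forms, and that their differentials are independent on $W$ outside a closed subset $S$ of dimension at most $1$. Then
\[
H^j(\mc{Y},\mc{K}(\mc{Y}))=0\qquad\text{for }j>a-r+2.
\]
\end{lem}
\begin{proof}
It suffices to prove this vanishing for the cones of the two arrows in \eqref{eq:gysin}.

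Up to a twist, the cohomology of the second cone in degree $j$ is $H^{j+2r}(\mc{Y}\setminus W)$. The variety $\mc{Y}\setminus W$ is covered by the $r$ open sets $\sigma_n\neq0$. Any intersection of these sets is proper over an affine variety of dimension at most $a$, with fibres of dimension at most $1$. By the Leray spectral sequence and Artin's theorem, it has no cohomology above degree $a+2$. The Mayer--Vietoris spectral sequence then shows that $\mc{Y}\setminus W$ has no cohomology above degree $a+r+1$. So the second cone has none above degree $a-r+1$.

On an affine \'etale neighbourhood in $\mc{Y}$, the same $r$ open sets and their intersections are affine. The complement of $W$ in such a neighbourhood thus has no cohomology above degree $a+r-1$. It follows that $i^!\Ql$ is concentrated in degrees at most $a+r$. The first cone is therefore concentrated in degrees at most $a-r$. It is supported on $S$, so it has no cohomology above degree $a-r+2$.
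\end{proof}

\begin{thebibliography}{99}
\bibitem{SGA4} M. Artin, A. Grothendieck and J.-L. Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas (SGA 4), Tome 3}, Lecture Notes in Math. 305, Springer, 1973.
\bibitem{BP} E. Bombieri and J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. 59 (1989), 337--357.
\bibitem{Car} L. Carlitz, \emph{Diophantine approximation in fields of characteristic $p$}, Trans. Amer. Math. Soc. 72 (1952), 187--208.
\bibitem{CGLLW} J. Champagne, Z. Ge, T. H. L\^e, Y.-R. Liu and T. D. Wooley, \emph{Equidistribution of polynomial sequences in function fields: resolution of a conjecture}, arXiv:2512.16118.
\bibitem{Del1} P. Deligne, \emph{Cohomologie \'etale (SGA $4\frac12$)}, Lecture Notes in Math. 569, Springer, 1977.
\bibitem{Del2} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980), 137--252.
\bibitem{HL} M. Hase-Liu, \emph{Birch's theorem over function fields with quadratically many variables}, arXiv:2608.27285.
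\bibitem{HB} D. R. Heath-Brown, \emph{Pair correlation for fractional parts of $\alpha n^2$}, Math. Proc. Cambridge Philos. Soc. 148 (2010), 385--407.
\bibitem{Hoo} C. Hooley, \emph{On the number of points on a complete intersection over a finite field}, with an appendix by N. M. Katz, J. Number Theory 38 (1991), 338--358.
\bibitem{Kat1} N. M. Katz, \emph{Affine cohomological transforms, perversity, and monodromy}, J. Amer. Math. Soc. 6 (1993), 149--222.
\bibitem{Kat2} N. M. Katz, \emph{Sums of Betti numbers in arbitrary characteristic}, Finite Fields Appl. 7 (2001), 29--44.
\bibitem{LRT} C. Lutsko, N. Rome and N. Technau, \emph{Poissonian correlations of $\alpha n^d$ mod $1$}, arXiv:2605.06974.
\bibitem{MY} J. Marklof and N. Yesha, \emph{Pair correlation for quadratic polynomials mod $1$}, Compos. Math. 154 (2018), 960--983.
\bibitem{PS} A. J. van der Poorten and J. Shallit, \emph{Folded continued fractions}, J. Number Theory 40 (1992), 237--250.
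\bibitem{RS} Z. Rudnick and P. Sarnak, \emph{The pair correlation function of fractional parts of polynomials}, Comm. Math. Phys. 194 (1998), 61--70.
\bibitem{RSZ} Z. Rudnick, P. Sarnak and A. Zaharescu, \emph{The distribution of spacings between the fractional parts of $n^2\alpha$}, Invent. Math. 144 (2001), 37--57.
\bibitem{Saw1} W. Sawin, \emph{Square-root cancellation for sums of factorization functions over short intervals in function fields}, Duke Math. J. 170 (2021), 997--1026.
\bibitem{Saw2} W. Sawin, \emph{The asymptotic in Waring's problem over function fields via a singular locus in the circle method}, arXiv:2412.14053.
\bibitem{Sko} A. N. Skorobogatov, \emph{Exponential sums, the geometry of hyperplane sections, and some Diophantine problems}, Israel J. Math. 80 (1992), 359--379.
\bibitem{SV} K.-O. St\"ohr and J. F. Voloch, \emph{Weierstrass points and curves over finite fields}, Proc. London Math. Soc. (3) 52 (1986), 1--19.
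\end{thebibliography}
\end{document}
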